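# Taubes compactness for arbitrary compact gauge groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taubes described divergent sequences of solutions of the Vafa–Witten, Kapustin–Witten and complex flatness equations with gauge group $SU(2)$ or $SO(3)$. We treat every compact connected group, with no Kähler or genericity assumption. A subsequence of the normalized Higgs fields converges locally uniformly, modulo conjugation, and without loss of energy. The limit is a Hölder continuous harmonic form, defined up to the Weyl group and smooth outside a closed set of Hausdorff codimension at least two. Away from this set the solutions decouple at an exponential rate. The proof uses no bound on the curvature of the connections.

## 1. Introduction

Let $G$ be a compact connected Lie group, with an invariant inner product on $\mathfrak g$, Cartan subalgebra $\mathfrak t$ and Weyl group $W$. Let $A$ be a connection on a principal $G$-bundle $P$ over a connected Riemannian manifold $M$ of dimension $m\ge2$. We consider three systems.

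* **(VW)** $m=4$, $a\in\Omega^+(\operatorname{ad}P)$, and $d_Aa=0$, $F_A^+=\frac12[a;a]$, in the notation of [T4].
* **(KW)** $m=4$, $a\in\Omega^1(\operatorname{ad}P)$, and $(F_A-a\wedge a)^+=0$, $(d_Aa)^-=0$, $d_A^*a=0$.
* **(F)** $m$ is arbitrary, $a\in\Omega^1(\operatorname{ad}P)$, the connection $A+ia$ is flat, and $d_A^*a=0$.

On a closed four-manifold, a solution of any member of the Kapustin–Witten family solves (KW) for one of the two orientations [KW, §3.3]. None of these systems bounds $\|a\|_{L^2}$. The compactness problem is to describe sequences along which this norm diverges.

### Previous results

For $SU(2)$ and $SO(3)$, Taubes showed that the normalized fields subconverge to a $\mathbb Z/2$ harmonic form. He treated (F) in dimension three [T1], (KW) [T2] and (VW) [T4], and proved that the zero set has codimension at least two [T3]. Zhang proved that this set is rectifiable [Z], and Li, Parise and Zhang obtained finer regularity [LPZ]. Parker proved exponential estimates when the connections converge [P]. Walpuski and Zhang [WZ] proved an abstract theorem in dimension three, under a hypothesis that they verify for the adjoint representations of $SU(2)$ and $SO(3)$.

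In higher rank, the corresponding results need a Kähler base. For curves they are due to Mochizuki [M] and Sagman–Smillie [SS]. In higher dimensions, He [H] treated the Hitchin–Simpson equations and Chen [C] treated the Vafa–Witten equations. Both describe the fields away from the discriminant locus of the limiting spectral cover, and that locus can be the whole manifold.

For (F) alone, one can also take limits of equivariant harmonic maps [KS] and use the regularity theory of maps to buildings [BDM]. This does not give uniform convergence of the Higgs fields, which are the derivatives of the maps.

To my knowledge, the higher rank problem on general Riemannian manifolds has remained open.

### Setting

Let $V,V'$ be Euclidean bundles with metric connections. Let $\gamma:T^*M\to\operatorname{Hom}(V,V')$ be parallel, with $|\gamma(\xi)v|=|\xi||v|$. Put $D=\sum\gamma_i\nabla_i$ and $\Delta=-\nabla^*\nabla$, and write $D^*D=\nabla^*\nabla+\mathcal R$.

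For a section $a$ of $V\otimes\operatorname{ad}P$, with components $a_\alpha$ in an orthonormal frame of $V$, we study
$$
D_Aa=0,\qquad \Delta_Aa=t^2\mathcal N(a)+\mathcal Ra,\qquad \mathcal N(a)_\alpha=-\sum_\beta[a_\beta,[a_\beta,a_\alpha]].\tag{1}
$$
All solutions are smooth. Replacing $a$ by $a/\lambda$ replaces $t$ by $\lambda t$. We write $[a,a]$ for the array $([a_\alpha,a_\beta])$.

Each of the three systems implies (1) with a fixed $t>0$.

* For (F), take $D=d\oplus d^*$. The Weitzenböck term in $\Delta_Aa_j$ is $\sum_i[F_{ij},a_i]=\mathcal N(a)_j$.
* For (KW), take $D=\sqrt2d^-\oplus d^*$. The term is $2\sum_i[F^+_{ij},a_i]$, which equals $\mathcal N(a)_j$ by the Jacobi identity.
* For (VW), take $D=\sqrt2d$ on $\Lambda^+$. The second equation is [T4, (2.1)], whose derivation is valid for any Lie algebra.

A field $a$ defines a gauge invariant section $[a]$ of $(V\otimes\mathfrak g)/G$. Every commuting tuple in $\mathfrak g$ is conjugate to a tuple in $\mathfrak t$, unique up to $W$. Thus $(V\otimes\mathfrak t)/W$ is a closed subspace of $(V\otimes\mathfrak g)/G$.

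Let $u$ be a continuous section of $(V\otimes\mathfrak t)/W$, and let $p$ represent $u(x)$, with stabilizer $W_p$. Near $x$, the section $u$ lifts uniquely to a continuous section $u_p$ of $(V\otimes\mathfrak t)/W_p$ through $p$. Its projection $\bar u_p$ to $V\otimes\mathfrak t^{W_p}$ is single-valued.

**Definition.** The section $u$ is *$W$-harmonic* if $D\bar u_p=0$ near $x$, for every such $x$ and $p$. Its *singular set* $Z$ is the closed set where the order of the stabilizer is not locally constant.

Off $Z$, the section $u$ has smooth local representatives $v$ with values in $V\otimes\mathfrak t^{W_v}$. The spaces $\mathfrak t^{W_v}$ glue to a flat Euclidean bundle $\mathcal I$ with finite holonomy. The representatives glue to a section $v$ of $V\otimes\mathcal I$ with $Dv=0$.

For $SU(2)$ and $u\not\equiv0$, the triple $(Z,\mathcal I,v)$ is a $\mathbb Z/2$ harmonic form. For $U(N)$, the section $u$ is an $N$-sheeted real spectral cover in $V$, whose sheets may have multiplicity.

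### New results

**Theorem 1.** Let $(A_n,a_n)$ solve (1) on $G$-bundles $P_n$, with $t_n\to\infty$ and $a_n$ bounded in $L^2_{\rm loc}$. After passing to a subsequence, the following hold.

**(a)** $[a_n]$ converges locally uniformly on all of $M$ to a $W$-harmonic section $u$.

**(b)** For each open $U\Subset M\setminus Z$ and all large $n$, there are isometric embeddings $\iota_n:\mathcal I|_U\to\operatorname{ad}P_n$ with abelian image such that
$$
\sup_U|a_n-\iota_nv|+\|\nabla_{A_n}(a_n-\iota_nv)\|_{L^2(U)}\to0,
$$
$$
\sup_U|[\iota_n,a_n]|+\|\nabla_{A_n}\iota_n\|_{L^2(U)}\le Ce^{-ct_n}.
$$
Here $C,c>0$ are independent of $n$.

**(c)** $|\nabla_{A_n}a_n|\to|\nabla u|$ and $t_n|[a_n,a_n]|\to0$ in $L^2_{\rm loc}(M)$.

**Theorem 2.** Every $W$-harmonic section $u$ is locally Hölder continuous, with an exponent depending only on $G$, $m$ and $\operatorname{rank}V$. Moreover $|\nabla u|\in L^2_{\rm loc}(M)$, and $Z$ has Hausdorff dimension at most $m-2$.

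**Corollary 3.** Let $(A_n,\phi_n)$ solve (VW), (KW) or (F) on a fixed bundle over a closed manifold, with $\|\phi_n\|_{L^2}\to\infty$. Then Theorems 1 and 2 apply to $a_n=\phi_n/\|\phi_n\|_{L^2}$, and $\|u\|_{L^2}=1$.

Suppose also that $u$ has trivial stabilizer at some point.

* On compact subsets of $M\setminus Z$, the curvature $F_{A_n}^+$ tends uniformly to zero at an exponential rate. For (F), this holds for $F_{A_n}$.
* For (KW) and (F), there is a finite set $\Theta$, empty for (F), with the following property. Near each point outside $Z\cup\Theta$, the connections subconverge modulo gauge, weakly in $W^{1,2}$, to an abelian connection. The limit is anti-self-dual for (KW) and flat for (F).

We make no further claim about the connections. For (VW), Taubes' theorem does not assert their convergence even in rank one. We also do not prove that $Z$ is rectifiable.

### Method

The guiding idea comes from Chen [C]: take the limit of the spectral data first, and then recover the fields through estimates of Simpson–Mochizuki type [S, M]. In the Kähler case the spectral data are holomorphic, so their compactness is automatic.

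Our replacement for holomorphicity is Proposition 5. It uses the fact that the orbit of a commuting tuple is isotropic for all the two-forms defined by the symbol of $D$. Using the first order equation in place of curvature bounds is an idea of Taubes [T4]. The proof of Theorem 2 follows the outline of Almgren's theory of multivalued functions [A, DS].

## 2. Conventions

Write $\gamma_i^*\gamma_j=\delta_{ij}+\sigma_{ij}$. The tensor $\sigma$ is parallel, and polarization gives $\sigma_{ij}=-\sigma_{ji}=-\sigma_{ij}^*$. We usually omit $A$ from $\nabla_A$. A solution of (1) satisfies
$$
\nabla_ia=-\sum_j\sigma_{ij}\nabla_ja,\tag{2}
$$
$$
\tfrac12\Delta|a|^2=|\nabla a|^2+t^2|[a,a]|^2+\langle\mathcal Ra,a\rangle.\tag{3}
$$

A *standard ball* is a closed geodesic ball $B_1$ on which the metric in normal coordinates, and the connection of $V$ in radial gauge, are within a fixed small $C^4$ distance of the flat ones. The radial gauge identifies the fibres of $V$ with $\mathbb R^k$. Sufficiently small balls $B_r$ rescale to standard balls, and this replaces $t$ by $rt$. In estimates for solutions of (1), constants never depend on $P,A,a$ or $t$.

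For $p\in\mathbb R^k\otimes\mathfrak t$, the stabilizer $H\subset G$ is the centralizer of a torus. It is therefore connected, and it is determined by its Weyl group $W_p$. The centre of $\mathfrak h$ is $\mathfrak z=\mathfrak t^{W_p}$, and $H$ acts trivially on it.

Choose a ball $O_p$ about $p$ that is disjoint from its translates by $W\setminus W_p$. Points of $O_p$ have the same stabilizer in $W$ as in $W_p$. Three facts follow.

* Where a $W$-harmonic section takes values in $O_p/W_p$, its lift is $W_p$-harmonic and has the same singular set.
* The projection $\bar u$ of a $W$-harmonic section to $V\otimes\mathfrak t^W$ solves $D\bar u=0$, and $u-\bar u$ is $W$-harmonic.
* Locally uniform limits of $W$-harmonic sections are $W$-harmonic, also when the operators converge smoothly. To see this, apply the second fact to the lifts.

Call a $W$-harmonic section *tame* if $Z$ is a null set, $|\nabla u|\in L^2_{\rm loc}$, and the following chain rule holds. For every smooth $W$-invariant function $\Psi$ on the total space of $V\otimes\mathfrak t$, the distributional gradient and Laplacian of $\Psi(u)$ are the functions computed pointwise on $M\setminus Z$. Section 5 shows that tameness is automatic.

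## 3. A differential inequality near a commuting orbit

Consider a solution with $|a|\le1$ on a standard ball, and put
$$\mathcal E=1+|\nabla a|^2.$$
Fix a smooth section $p$ of $V\otimes\mathfrak t$ with constant stabilizer $H$. Constants may depend on $p$. If $p$ is constant in the radial gauge, they are uniform over standard balls.

Write $\mathfrak g=\mathfrak h\oplus\mathfrak m$ orthogonally. The operator $S=-\sum_\alpha(\operatorname{ad}p_\alpha)^2$ is positive definite on $\mathfrak m$. The $\operatorname{ad}p_\alpha$ are commuting skew operators, so $\langle[\xi,p_\alpha],[\eta,p_\beta]\rangle$ is symmetric in $\alpha,\beta$. Hence $\langle[\xi,p],\sigma_{ij}[\eta,p]\rangle=0$. Also $\langle[\xi,p_\alpha],p_\beta\rangle=0$. Therefore
$$
\Big|\sum_i\gamma_i[\xi_i,p]\Big|^2=\sum_i|[\xi_i,p]|^2,\qquad \langle[\xi,p],\sigma_{ij}p\rangle=0.\tag{4}
$$

Let $\varrho$ be the fibrewise distance to the orbit $G\cdot p$. For small $\delta_0$, the function $\varrho^2$ and the nearest point map $\Pi$ are smooth on $\{\varrho<3\delta_0\}$. We also write $\varrho$ for $\varrho(a)$, and note that $|\nabla\varrho|\le C\sqrt{\mathcal E}$.

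Where $\varrho<3\delta_0$, choose a frame of $P$ in which $\Pi(a)=p$. Write $a=p+w$, and let $\nu$ be the $\mathfrak m$-component of $w$. Then $|w|=\varrho$. Since $w$ is normal to the orbit,
$$
\sum_\alpha[p_\alpha,\nu_\alpha]=0.\tag{5}
$$

For a smooth equivariant fibre map $\Psi$, with fibre derivatives $\Psi'$ and $\Psi''$, the chain rule gives
$$
\nabla\Psi(a)=\Psi'\nabla a+O(1),\qquad
\Delta\Psi(a)=\sum_i\Psi''(\nabla_ia,\nabla_ia)+t^2\Psi'\mathcal N(a)+O(\sqrt{\mathcal E}).\tag{6}
$$
The errors come only from $\mathcal R$ and the dependence of $\Psi$ on the base point.

**Lemma 4.** If $\delta_0$ is small, then $\langle\mathcal N(a),w\rangle\ge0$ and $\Delta\varrho^2\ge c_0\mathcal E-C$ on $\{\varrho\le2\delta_0\}$, with $c_0>0$.

*Proof.* Set $(L\nu)_{\alpha\beta}=[p_\alpha,\nu_\beta]-[p_\beta,\nu_\alpha]$. By (5), $|L\nu|^2=2\langle S\nu,\nu\rangle\ge c|\nu|^2$. The $\mathfrak m$-component of $[a,a]$ is $L\nu+O(\varrho|\nu|)$. Thus $|L\nu|\le2|[a,a]|$ for small $\varrho$, and
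$$
\langle\mathcal N(a),w\rangle=\langle\mathcal N(a),a\rangle-\langle\mathcal N(a),p\rangle=|[a,a]|^2-\tfrac12\langle[a,a],L\nu\rangle\ge0.
$$

Split $\nabla_ia=X_i^\top+X_i^\perp$ into parts tangent and normal to the orbit at $p$. By (4) and $D_Aa=0$,
$$
\sum|X_i^\top|^2=\Big|\sum\gamma_iX_i^\perp\Big|^2\le m\sum|X_i^\perp|^2.
$$
The function $\frac12\varrho^2$ has fibre gradient $w$ and fibre Hessian $X\mapsto|X^\perp|^2+O(\varrho|X|^2)$. So (6) gives
$$\tfrac12\Delta\varrho^2\ge\big(\tfrac1{m+1}-C\varrho\big)|\nabla a|^2-C\sqrt{\mathcal E}.\qquad\square$$

We do not yet know that $a$ stays near the orbit. The next inequality holds everywhere, at the cost of a divergence term supported away from the orbit.

Fix a smooth nondecreasing function $\zeta$ with $\zeta(s)=s^2$ for $0\le s\le\delta_0$ and $\zeta$ constant for $s\ge2\delta_0$. Put $f=f_p=\zeta(\varrho)$.

**Proposition 5.** There are constants $K,\delta>0$ and a vector field $Y$ such that
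$$
0\le f\le K,\quad|\nabla f|^2\le K\mathcal E,\quad|Y|^2\le K\mathcal E\,\mathbf 1_{\{f>\delta\}},\quad
\Delta f+\operatorname{div}Y\ge\mathcal E/K-K.\tag{7}
$$
The same holds weakly if $a$ is replaced by a tame $W$-harmonic section with $|u|\le1$.

*Proof.* The fibre gradient of $f$ vanishes for $\varrho\ge2\delta_0$ and is a nonnegative multiple of $w$ elsewhere. By Lemma 4 and (6), for some $K_0$,
$$
\Delta f\ge c_0\mathcal E-K_0\mathcal E\,\mathbf 1_{\{\varrho\ge\delta_0\}}-C.\tag{8}
$$

Multiply $\Pi$ by an invariant cutoff to obtain a smooth equivariant map $\hat\Pi$ that equals $\Pi$ on $\{\varrho\le2\delta_0\}$. Define
$$
\beta_{ij}=\langle\hat\Pi(a),\sigma_{ij}a\rangle,\qquad J_i=\tfrac12\nabla_i|a|^2+\sum_j\nabla_j\beta_{ij}.
$$
Since $\beta$ is a two-form and $(d^*)^2=0$, we have $\operatorname{div}J=\frac12\Delta|a|^2\ge\mathcal E-C$. By (2),
$$
J_i=\langle a-\hat\Pi(a),\nabla_ia\rangle+\sum_j\langle\nabla_j\hat\Pi(a),\sigma_{ij}a\rangle.
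$$
Where $\varrho\le\delta_0$, we have $\nabla_j\hat\Pi(a)=[\xi_j,p]+O(1)$ with $|\xi_j|\le C\sqrt{\mathcal E}$. By (4), $\langle[\xi_j,p],\sigma_{ij}a\rangle=\langle[\xi_j,p],\sigma_{ij}w\rangle$. Hence
$$
|J|\le C(\varrho\sqrt{\mathcal E}+1).
$$
This bound also holds where $\varrho\ge\delta_0$, because $|J|\le C\sqrt{\mathcal E}$ everywhere.

For $0<s_0<\delta_0$, choose a smooth $\psi:[0,\infty)\to[0,1]$ with $\psi=0$ on $[0,s_0]$, $\psi=1$ on $[\delta_0,\infty)$, and $s|\psi'(s)|\le2/\log(\delta_0/s_0)$. Then
$$
\operatorname{div}(\psi(\varrho)J)\ge\mathcal E\,\mathbf 1_{\{\varrho\ge\delta_0\}}-\frac{C\mathcal E}{\log(\delta_0/s_0)}-C(s_0)\sqrt{\mathcal E},
$$
where the first constant $C$ is independent of $s_0$. Choose $s_0$ with $K_0C/\log(\delta_0/s_0)\le c_0/2$. Adding $K_0$ times this inequality to (8) gives (7), with $Y=K_0\psi(\varrho)J$ and $\delta=s_0^2$.

Now let $u$ be tame. Its smooth local representatives, with the trivial connection, solve (1) for every $t$. So the pointwise inequalities hold off $Z$. By tameness, $\Delta f$ and $\operatorname{div}J=\frac12\Delta|u|^2$ are integrable functions given by their pointwise values. Also $J\in L^2$ and $\psi(\varrho)\in W^{1,2}\cap L^\infty$, so the product rule applies. $\square$

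## 4. Equicontinuity

For balls with a common centre $y$ inside a standard ball, put
$$
h(r)=r^{1-m}\int_{\partial B_r(y)}f,\qquad E(r)=r^{2-m}\int_{B_r(y)}\mathcal E.
$$

**Lemma 6.** Suppose that a continuous $f\in W^{1,2}$, an integrable $\mathcal E\ge1$ and a vector field $Y$ satisfy (7) weakly. There are $\epsilon_0,C>0$, depending only on $K,\delta,m$, such that $\epsilon:=h(r)+E(r)\le\epsilon_0$ implies $f(y)\le C\epsilon$.

*Proof.* Integrating (7) over $B_s(y)$ gives, for almost every $s$,
$$
h'(s)\ge\frac{E(s)}{Ks}-Cs-s^{1-m}\int_{\partial B_s}|Y|.
$$
Put $r_j=2^{-j}r$ and $E_j=E(r_j)$. Integration over $[r_l,r]$ gives
$$
h(r_l)+c\sum_{j=1}^lE_j\le h(r)+Cr^2+C\sum_{j=0}^{l-1}r_j^{1-m}\int_{B_{r_j}}|Y|.\tag{9}
$$

Suppose the mean of $f$ over $\partial B_{r_j}$ is at most $\delta/2$. Apply the Sobolev–Poincaré inequality with exponent $2+4/m$ to $f$ minus this mean. It gives
$$r_j^{-m}|\{f>\delta\}\cap B_{r_j}|\le CE_j^{1+2/m}.$$
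By Cauchy–Schwarz, the $j$th term of the last sum in (9) is then at most $CE_j^{1+1/m}$.

Let $T_l=\max_{j\le l}h(r_j)+\sum_{j=0}^lE_j$, so that $T_0=\epsilon$. Note that $r^2\le CE_0$. Whenever $T_{l-1}$ is below a fixed small constant, we obtain
$$
T_l\le C_1\epsilon+C_1T_{l-1}^{1+1/m},
$$
with $C_1\ge1$. For small $\epsilon_0$, induction gives $T_l\le2C_1\epsilon$ for all $l$. Let $l\to\infty$. $\square$

**Proposition 7.** For every $\eta>0$ there are $\theta,t_0>0$ with the following property. Let $a$ be either a solution of (1) with $t\ge t_0$ or a tame $W$-harmonic section. Suppose $|a|\le1$ on a standard ball. Then there is $p\in\mathbb R^k\otimes\mathfrak t$ such that $\operatorname{dist}(a,G\cdot p)\le\eta$ on $B_\theta$.

*Proof.* For each constant $p$ with $|p|\le1$, there is $\epsilon_p>0$ such that
$$
\frac1{|B_r|}\int_{B_r}f_p+E(r)\le\epsilon_p\quad\Longrightarrow\quad\operatorname{dist}(a,G\cdot p)\le\eta\ \text{ on }B_{r/2}.\tag{10}
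$$
Indeed, about each $y\in B_{r/2}$ there is a radius $r'\in[r/4,r/2]$ with $h(r')+E(r')\le C\epsilon_p$. Proposition 5 and Lemma 6 then apply.

The open invariant sets $\{f_p<\epsilon_p/2\}$ cover the commuting tuples of norm at most one. By compactness, finitely many of them, for $p_1,\dots,p_L$, cover $\{|q|\le1,\ |[q,q]|\le\tau\}$ for some $\tau>0$.

By (3), the derivation of (9) applies to $f=|a|^2$ with $Y=0$. Thus $\sum_{j\ge1}E(2^{-j})\le C$. Given an integer $l$, some $r\in[2^{-l},1/2]$ therefore has $E(r)\le C/l$.

For a solution, (3) also gives $t^2\int_{B_{1/2}}|[a,a]|^2\le C$. If $t\ge t_0(l)$, then $|[a,a]|\le\tau$ on at least half of $B_r$. For a $W$-harmonic section this is automatic. So for some $i$, the function $(f_{p_i}-\epsilon_{p_i}/2)_+$ vanishes on a fraction at least $1/(2L)$ of $B_r$. Poincaré's inequality gives
$$
\frac1{|B_r|}\int_{B_r}f_{p_i}\le\epsilon_{p_i}/2+C_\eta\sqrt{E(r)}.
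$$
Choose $l$ large, depending on $\eta$. Then (10) applies, and we take $\theta=2^{-l-1}$. $\square$

## 5. Proof of Theorem 2

A smooth solution of $Dv=0$ satisfies $\langle v,\nabla_iv\rangle=\sum_j\langle\sigma_{ij}v,\nabla_jv\rangle$ by (2). Differentiating and using (2) again gives
$$
2\langle\nabla_iv,\nabla_lv\rangle=\nabla_l\langle v,\nabla_iv\rangle-\sum_j\nabla_j\langle\sigma_{ij}v,\nabla_lv\rangle+\sum_j\langle\sigma_{ij}v,R_{jl}v\rangle,\tag{11}
$$
where $R$ is the curvature of $V$. Every term is $W$-invariant.

We prove the following for all compact connected groups, by induction on $|W|$.

1. Every $W$-harmonic section is tame and satisfies (11) weakly.
2. On a standard ball, $\operatorname{dist}(u(y),u(0))\le C|y|^\alpha\sup_{B_1}|u|$. The distance is taken in $(\mathbb R^k\otimes\mathfrak t)/W$, and $C,\alpha>0$ depend only on $G,m,k$.
3. $\dim Z\le m-2$.

For single-valued solutions, and in particular for $W=1$, these follow from linear elliptic theory.

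In general write $u=\bar u+u'$, and assume $u'\not\equiv0$. Put $\rho=|u'|$, $Z_0=\{\rho=0\}$ and $\Omega=M\setminus Z_0$. On $\Omega$ all stabilizers are proper subgroups of $W$. The inductive hypothesis therefore applies locally there, to both $u$ and $u'$. Set $\nabla u'=0$ on $Z_0$.

### Step 1. Extending identities across $Z_0$

On $\Omega$ we have $|\nabla\rho|\le|\nabla u'|$ and, weakly,
$$
\tfrac12\Delta\rho^2=|\nabla u'|^2+\langle\mathcal Ru',u'\rangle.\tag{12}
$$
Let $\chi_\epsilon=\chi(\rho/\epsilon)$, where $\chi$ is smooth and nondecreasing, zero on $[0,1]$ and one on $[2,\infty)$. Test (12) with $\varphi^2\chi_\epsilon$, for $\varphi\in C_c^\infty(M)$. The term containing $\chi'$ has a favourable sign, so
$$\int\varphi^2\chi_\epsilon|\nabla u'|^2\le C\int(\varphi^2+|\nabla\varphi|^2)\rho^2.$$
Hence $|\nabla u'|\in L^2_{\rm loc}(M)$.

This gives a **removal principle**. Let $X$ be a tensor on $\Omega$ with $|X|\le C\rho(1+|\nabla u'|)$. Let $\mathcal L$ be a first order linear operator with smooth coefficients on $M$. Suppose $\mathcal LX=F$ weakly on $\Omega$, and the extension of $F$ by zero is locally integrable on $M$. Then the extensions by zero satisfy $\mathcal LX=F$ on $M$.

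To prove this, multiply $X$ by $\chi_\epsilon$. The error is bounded by $C(1+|\nabla u'|^2)\mathbf 1_{\{\epsilon<\rho<2\epsilon\}}$, which tends to zero in $L^1_{\rm loc}$.

It follows that $\rho\in W^{1,2}_{\rm loc}(M)$ and that invariant quadratic expressions in $u'$ have the expected weak gradients. It also follows that $u'$ satisfies (11) and (12) on all of $M$.

Take the divergence of (11) in the index $i$. By (12), the first term on the right gives $\nabla_l|\nabla u'|^2$ plus curvature terms. The second gives only curvature terms, because it is skew in $i,j$. Thus
$$
T_{il}=2\langle\nabla_iu',\nabla_lu'\rangle-\delta_{il}|\nabla u'|^2
\quad\text{satisfies}\quad
|\operatorname{div}T|\le C(\rho^2+\rho|\nabla u'|).\tag{13}
$$

### Step 2. The frequency function

About any point $x$, and for small $r$, put
$$
h=r^{1-m}\!\int_{\partial B_r}\!\rho^2,\qquad
\mathsf D=r^{2-m}\!\int_{B_r}\!|\nabla u'|^2,\qquad
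I=\mathsf D+r^{2-m}\!\int_{B_r}\!\langle\mathcal Ru',u'\rangle.
$$
By (12), $I=r^{2-m}\int_{\partial B_r}\langle u',\nabla_ru'\rangle$ for almost every $r$. Poincaré's inequality gives $r^{-m}\int_{B_r}\rho^2\le C(h+\mathsf D)$. So $I\ge-Cr^2h$ and $h+\mathsf D\le2(h+I)$ for small $r$.

Differentiate $h$, and pair (13) on $B_r$ with the radial vector field $r\partial_r$. The covariant derivative of this field is $\mathrm{id}+O(r^2)$. We obtain
$$
h'=\frac{2I}r+O(r)h,\qquad I'=2r^{2-m}\int_{\partial B_r}|\nabla_ru'|^2+O(r)(h+I).
$$
Where $h>0$, the frequency $N=I/h$ therefore satisfies
$$
\frac d{dr}\Big(e^{Cr^2}(N+1)\Big)\ge\frac{2r^{2-m}}h\int_{\partial B_r}\Big|\nabla_ru'-\frac Nru'\Big|^2,\qquad(\log h)'=\frac{2N}r+O(r).\tag{14}
$$
For constant coefficients on $\mathbb R^m$, this holds at all radii with $C=0$ and no error term.

If $h(r_1)>0$, then (14) bounds $N$ below the radius $r_1$ and shows that $h>0$ on $(0,r_1]$. So if $u'$ vanishes near a point, it vanishes on a ball of locally uniform radius about that point. Since $M$ is connected and $u'\not\equiv0$, this cannot happen.

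Thus, at every $x$ and for small $r$, we have $h(r)>0$ and $h(2r)\le C_xh(r)$. The limit $N(0+)$ exists, and $e^{Cr^2}h$ is nondecreasing. The mean value inequality for (12) now gives
$$
\sup_{B_r}\rho^2\le C_xh(r)\le\frac{C_x'}{|B_r|}\int_{B_r}\rho^2.\tag{15}
$$
Hence $Z_0$ has no point of Lebesgue density one, and is a null set.

### Step 3. Tameness

Let $\Psi$ be smooth and invariant. For $q\in V\otimes(\mathfrak t^W)^\perp$, the function $\Psi(\bar u+q)-\Psi(\bar u)$ is $W$-invariant, so it has no linear term in $q$. Consequently $\Psi(u)-\Psi(\bar u)$ is $O(\rho^2)$. On $\Omega$ its gradient is $O(\rho(1+|\nabla u'|))$ and its Laplacian is $O(1+|\nabla u'|^2)$. Two applications of the removal principle show that $u$ is tame.

Identity (11) for $u$ is the sum of the identities for $\bar u$ and $u'$. This proves assertion 1.

### Step 4. Hölder continuity

Since $\bar u$ obeys an interior gradient estimate, assume $\bar u=0$. The compact set $\{\bar q=0,\ \frac14\le|q|\le1\}/W$ is covered by finitely many sets $O_p/W_p$ with $W_p\ne W$. Choose $\eta\le\frac14$ so that each closed $\eta$-ball centred in this compact set lies in one of them.

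Put $s(r)=\sup_{B_r}|u|$. On bounded sets of commuting tuples, the quotient metrics for $G$ and $W$ are uniformly equivalent, by compactness. Proposition 7 applies by assertion 1. After rescaling, it gives a fixed $\theta\le\frac12$ with
$$
\operatorname{dist}(u(y),u(0))\le\eta\,s(r)\qquad\text{for }y\in B_{\theta r},\ r\le1.
$$
There are two cases.

* If $|u(0)|\le s(r)/4$, then $s(\theta r)\le s(r)/2$.
* Otherwise $u/s(r)$ lifts on $B_{\theta r}$ to a $W_p$-harmonic section with $W_p\neq W$. By induction, $\operatorname{dist}(u(y),u(0))\le C(|y|/\theta r)^{\alpha'}s(r)$ there.

Apply this at $r=1,\theta,\theta^2,\dots$ until the second case occurs, if it ever does. This proves assertion 2 with $\alpha=\min\{\alpha',\log2/\log(1/\theta)\}$.

### Step 5. The dimension bound

By induction it suffices to show that $\dim Z_0\le m-2$. We use Federer's dimension reduction.

For $x\in Z_0$, put $u_r(y)=u'(\exp_x(ry))/\sqrt{h(r)}$. By (15), doubling and assertion 2, every sequence $r\to0$ has a subsequence along which $u_r$ converges locally uniformly on $\mathbb R^m$. The limit $u_0$ is $W$-harmonic for a constant coefficient operator. It satisfies $\bar u_0=0$, $u_0(0)=0$ and $\int_{\partial B_1}|u_0|^2=1$.

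We have $|\partial_r\rho-N\rho/r|\le|\nabla_ru'-Nu'/r|$. Integrate (14) over the rescaled annuli and pass to the limit in distributions. This shows that $|u_0|$ is homogeneous of degree $N(0+)$. The degree is positive, since $u_0$ is continuous, nonzero and vanishes at the origin.

Suppose $\mathcal H^d(Z_0)>0$ for some $d>m-2$. At $\mathcal H^d$-almost every $x\in Z_0$, the Hausdorff content satisfies $\limsup_{r\to0}r^{-d}\mathcal H^d_\infty(Z_0\cap B_r(x))>0$ [Si, §3]. Blow up along radii realizing this. Every neighbourhood of $\{u_0=0\}\cap B_1$ eventually contains $\{u_r=0\}\cap B_1$. Hence $\mathcal H^d(\{u_0=0\})>0$.

Suppose $|u_0|$ is translation invariant along a subspace $\Lambda$ of dimension at most $m-2$, possibly zero. Since $\mathcal H^d(\Lambda)=0$, we can repeat the construction at a zero $y\notin\Lambda$. By the homogeneity of $|u_0|$, the norm of the new limit is invariant along $\Lambda+\mathbb Ry$.

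After finitely many steps we obtain a nonzero $W$-harmonic $u_*$ whose norm is homogeneous of some degree $N_*>0$ and invariant along a hyperplane $\Lambda$. Its frequency about each $y\in\Lambda$ is constantly $N_*$. By (14), at every regular point $z$,
$$\nabla_{z-y}u_*(z)=N_*u_*(z)\qquad\text{for all }y\in\Lambda.$$
So the derivatives of $u_*$ along $\Lambda$ vanish. Since $Du_*=0$ and $\gamma(\xi)$ is injective for $\xi\ne0$, the normal derivative vanishes too. Then $N_*u_*=0$ almost everywhere, a contradiction.

This proves assertion 3, and with it Theorem 2. $\square$

## 6. Exponential decoupling

Return to the setting of Section 3, and suppose $\varrho\le\delta_0$ on the whole standard ball. The frames in which $\Pi(a)=p$ form a smooth reduction of $P$ to $H$. On it write $A=A^0+\omega$, where $A^0$ is an $H$-connection and $\omega$ takes values in $\mathfrak m$.

Since $p$ takes values in $V\otimes\mathfrak z$, its $\nabla^0$-derivatives do not involve $A^0$. From $[\omega,p]=\nabla\Pi(a)-\nabla^0p$ we get $|\omega|+|\nabla^0a|\le C\sqrt{\mathcal E}$.

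**Proposition 8.** There are $\delta_1,t_1,c,C>0$ such that, if $\varrho\le\delta_1$ on $B_1$ and $t\ge t_1$, then
$$
\sup_{B_{1/2}}|\nu|+\|\omega\|_{L^2(B_{1/2})}\le Ce^{-ct}.
$$

*Proof.* The $\mathfrak m$-component of $D_Aa=0$ is
$$\sum_i\gamma_i\big(\nabla_i^0\nu+[\omega_i,p]+[\omega_i,w]^{\mathfrak m}\big)=0.$$
By (4), this gives $|\omega|\le C|\nabla^0\nu|$ when $\delta_1$ is small.

Put $\kappa=\sum_i\nabla_i^0\omega_i$, which takes values in $\mathfrak m$, and put $\Xi=|\nu|+\sqrt{\mathcal E}\,|\nabla^0\nu|$. We have
$$
\Delta_Aa=\Delta^0a+[\kappa,a]+2\sum_i[\omega_i,\nabla_i^0a]+\sum_i[\omega_i,[\omega_i,a]].
$$
The polynomial $\mathcal N(a)^{\mathfrak m}$ vanishes when $\nu=0$. Linearizing at $p$ and using (5) gives $\mathcal N(a)^{\mathfrak m}=S\nu+O(\varrho|\nu|)$. So the $\mathfrak m$-component of the second equation in (1) reads
$$
\Delta^0\nu+[\kappa,p]=t^2S\nu+O\big(\varrho t^2|\nu|+\varrho|\kappa|+\Xi\big).\tag{16}
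$$

Apply the map $X\mapsto\sum_\alpha[p_\alpha,X_\alpha]$ to (16). It sends $[\kappa,p]$ to $S\kappa$. Differentiating (5) twice shows that it sends $\Delta^0\nu$ to $O(\Xi)$. For small $\delta_1$, we conclude that $|\kappa|\le C(t^2|\nu|+\Xi)$.

Next pair (16) with $\nu$, which is orthogonal to $[\kappa,p]$. For small $\delta_1$ this gives $\langle\Delta^0\nu,\nu\rangle\ge ct^2|\nu|^2-C\Xi|\nu|$. Therefore
$$
\Delta|\nu|^2\ge|\nabla^0\nu|^2+(ct^2-C_1\mathcal E)|\nu|^2.
$$

We have no pointwise bound on $\mathcal E$. We absorb it with a weight, as in the theory of harmonic maps with small image. Put $\lambda=(2C_1+1)/c_0$ and $g=(1+\lambda\varrho^2)|\nu|^2$, and require $\lambda\delta_1^2\le1$. By Lemma 4,
$$
\Delta g\ge|\nabla^0\nu|^2+(ct^2+\mathcal E-C)|\nu|^2-C\varrho\sqrt{\mathcal E}\,|\nu||\nabla^0\nu|.
$$
For small $\delta_1$ and large $t_1$, it follows that
$$
\Delta g\ge\tfrac12|\nabla^0\nu|^2+c't^2g.\tag{17}
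$$

For small $c''>0$, the function $b=\exp(c''t(|x|^2-1))$ satisfies $\Delta b\le c't^2b$. The maximum principle gives $g\le Cb$, which is the bound on $\nu$. Integrating (17) against a cutoff supported in $B_{3/4}$ bounds $\|\nabla^0\nu\|_{L^2(B_{1/2})}$, and hence $\|\omega\|_{L^2(B_{1/2})}$. $\square$

## 7. Proofs of Theorem 1 and Corollary 3

**Proof of Theorem 1(a).** By (3) and the mean value inequality, the $a_n$ are locally uniformly bounded. In each local argument we may therefore rescale so that $|a_n|\le1$.

By Proposition 7, the sections $[a_n]$ are equicontinuous at every point, and their distance to $(V\otimes\mathfrak t)/W$ tends to zero. The Arzelà–Ascoli theorem gives a subsequence converging locally uniformly to a continuous section $u$ of $(V\otimes\mathfrak t)/W$.

Fix $x$, and extend a representative $p$ of $u(x)$ as a constant in radial gauge. On a small ball about $x$, Proposition 8 applies for all large $n$. In the associated reduction, the central component $a_n^{\mathfrak z}$ is an ordinary section of $V\otimes\mathfrak z$, and
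$$
(\nabla_{A_n}a_n)^{\mathfrak z}=\nabla(a_n^{\mathfrak z})+[\omega_n,\nu_n]^{\mathfrak z}.\tag{18}
$$
Thus $D(a_n^{\mathfrak z})\to0$ in $L^2$ near $x$.

The component $a^{\mathfrak z}$ is a continuous function of $[a]$ near the orbit. If $q\in\mathbb R^k\otimes\mathfrak t$ is close to $p$, then $q-p$ is normal to the orbit, so $\Pi(q)=p$. Hence $a_n^{\mathfrak z}\to\bar u_p$ uniformly near $x$. It follows that $D\bar u_p=0$, so $u$ is $W$-harmonic.

**Proof of (b) and (c).** On $U$, let $\Pi$ be the nearest point map onto the orbit $u(x)$. It is defined at $a_n(x)$ for large $n$.

Near a point of $\overline U$, take $p$ to be a smooth representative of $u$. This identifies $\mathcal I$ with $\mathfrak z$. Define $\iota_n$ to be the inclusion $\mathfrak z\subset\mathfrak g$ in any frame in which $\Pi(a_n)=p$. This is independent of the frame, because $H$ fixes $\mathfrak z$. It is also compatible with changing $p$ by an element of $W$. So $\iota_n$ is defined on all of $U$, and
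$$
\iota_nv=\Pi(a_n),\qquad\nabla_{A_n}\iota_n=[\omega_n,\iota_n],\qquad[\iota_n,a_n]=[\iota_n,\nu_n].
$$
Part (a) gives $\sup_U|a_n-\iota_nv|\to0$. Proposition 8, on a finite cover of $\overline U$, gives the exponential estimates.

By Section 5, $u$ is tame. Since $|a_n|^2\to|u|^2$ locally uniformly, (3) gives
$$
\int\varphi\big(|\nabla a_n|^2+t_n^2|[a_n,a_n]|^2\big)\to\int\varphi|\nabla u|^2\qquad\text{for all }\varphi\in C_c^\infty(M).\tag{19}
$$
Let $\varphi\ge0$ be supported in a small ball in $M\setminus Z$. By (18), integration by parts and the uniform convergence $a_n^{\mathfrak z}\to v$, we have $\int\varphi\langle\nabla a_n,\iota_n\nabla v\rangle\to\int\varphi|\nabla v|^2$. Expanding the square and using (19),
$$
\int\varphi\big(|\nabla a_n-\iota_n\nabla v|^2+t_n^2|[a_n,a_n]|^2\big)\to0.
$$
Together with the bound on $\nabla_{A_n}\iota_n$, this completes (b). It also proves (c) away from $Z$.

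Finally, $Z$ is closed and null. Given a compact subset of $Z$, we can choose $\varphi\ge0$ equal to one near it with $\int\varphi|\nabla u|^2$ arbitrarily small. Then (19) extends (c) across $Z$. $\square$

**Proof of Corollary 3.** The normalized fields solve (1) with $t_n$ a fixed multiple of $\|\phi_n\|_{L^2}$. Uniform convergence gives $\|u\|_{L^2}=1$.

Since $\dim Z\le m-2$, the set $M\setminus Z$ is connected. If the stabilizer is trivial at one point, it is trivial nearby, and hence on all of $M\setminus Z$. Then $\mathfrak h=\mathfrak t$, so
$$t_n^2|[a_n,a_n]|\le Ct_n^2|\nu_n|\le Ce^{-ct_n}$$
on compact subsets. The curvature equations give the first assertion.

For (KW), Chern–Weil theory for $A_n+i\phi_n$ shows that $\|F_{A_n}-\phi_n\wedge\phi_n\|_{L^2}^2+\|d_{A_n}\phi_n\|_{L^2}^2$ depends only on $P$. Pass to a subsequence for which the measures $|F_{A_n}-\phi_n\wedge\phi_n|^2$ converge. Let $\Theta$ be the finite set of atoms of the limit whose mass is at least Uhlenbeck's threshold. For (F), let $\Theta=\emptyset$.

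Uhlenbeck's theorem [U] says that a connection on a ball with small $L^{m/2}$ curvature has a gauge in which its $W^{1,q}$ norm is controlled by the $L^q$ norm of its curvature. We use $q=\max(2,m/2)$. The theorem applies on a small ball about each point outside $Z\cup\Theta$, and gives a weak subsequential limit $A_\infty$. This limit is anti-self-dual for (KW) and flat for (F).

In these gauges the $\iota_n$ are bounded in $W^{1,2}$. By Theorem 1(b), they subconverge to an $A_\infty$-parallel isometric embedding of $\mathfrak t$ whose image is a Cartan subalgebra. Hence $A_\infty$ reduces to a maximal torus on the ball. $\square$
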